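\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\GF}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\phihat}{\hat{\varphi}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Elliptic curves of every rank]
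{Elliptic curves of every rank \\ over global fields of characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be the function field of an arbitrary curve over a finite field of
characteristic~$2$. We prove that for every integer $r\ge0$ there are
infinitely many elliptic curves $E$ over $K$ with $E(K)\cong\Z^r$. The curves
are non-isotrivial, their Tate--Shafarevich groups are finite of odd order, and
they satisfy the conjecture of Birch and Swinnerton-Dyer. As a consequence,
every nonnegative integer is the rank of an elliptic curve over every infinite
finitely generated field of characteristic~$2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

In characteristic $2$, an elliptic curve with nonzero $j$-invariant has an
equation
$$E_{a,b}\colon\quad y^2+xy=x^3+ax^2+b .$$
We consider such curves over global fields when $a$ and $b$ have poles of the
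same odd order at one well-chosen prime. In this situation the leading terms of
the poles can be used to force rational points to exist, while the remaining
terms are free, and can be used to remove everything else from the $2$-Selmer
group.

The problem behind this construction is to determine, for a given global field
$K$, which integers occur as ranks of elliptic curves over~$K$. For an arbitrary
number field, Mazur and Rubin~\cite{MR} showed that $0$ occurs, Koymans and
Pagano~\cite{KP} and Zywina~\cite{Zywina1} showed that $1$ occurs, and
Zywina~\cite{Zywina2} has obtained some further small values. Over function
fields ranks are unbounded, by work of Tate and Shafarevich~\cite{TS}, of
Elkies~\cite{Elkies} in characteristic~$2$, and of Ulmer~\cite{Ulmer:Annals} for
non-isotrivial curves. Ranks have since been computed exactly in many families
over rational function fields~\cite{BGST,CHU,Griffon,PU}. Such a curve can be
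pulled back to any function field $K$, but its rank may then grow, so one
obtains only a lower bound. Here we solve the problem for all global fields of
characteristic~$2$, whatever their genus and their field of constants.

\begin{theorem}
\label{T:main}
Let $K$ be a global field of characteristic $2$ and let $r\ge 0$ be an integer.
There are infinitely many elliptic curves $E$ over $K$, no two of them isogenous
over the algebraic closure of $K$, such that{\rm:}
\begin{enumerate}
\item the $j$-invariant of $E$ is nonconstant{\rm;}
\item $E(K)\cong\Z^r${\rm;}
\item the Tate--Shafarevich group of $E$ over $K$ is finite of odd order, and the
conjecture of Birch and Swinnerton-Dyer holds for $E$ over~$K$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{C:fg}
Let $K$ be an infinite finitely generated field of characteristic~$2$. For every
$r\ge0$ there are infinitely many elliptic curves $E$ over $K$ with
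$E(K)\cong\Z^r$.
\end{corollary}

Our curves are defined over the bottom field of a tower
$k(u)\subseteq k(t)\subset K$, where $k$ is the field of constants of $K$ and $u$
is an additive polynomial in~$t$. They acquire $r$ independent points over
$k(t)$, each coming from a quadratic twist of rank~$1$. The idea of getting one
zero of an $L$-function from each Frobenius orbit of characters in a tower is due
to Ulmer~\cite{Ulmer:Inv}, and Pries and Ulmer~\cite{PU} carried it over to
Artin--Schreier towers. To pass from zeros to points we use Qiu's Gross--Zagier
formula~\cite{Qiu}. For the upper bound over $K$ we use Kramer's descent by the
Frobenius isogeny~\cite{Kramer}. As in~\cite{Zywina1}, we design the curve so
that a descent by isogeny is sharp, and as in~\cite{MR} we find the necessary
prime with the Chebotarev density theorem. The step that makes the descent sharp
is particular to characteristic~$2$: a local field then has infinitely many
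square classes, so arbitrarily many symbols over $K$ can be prescribed at a
single prime of~$k(u)$.

Section~\ref{S:basic} reviews the descent and contains the local calculations.
In Section~\ref{S:rankone} we introduce our curves and give a condition under
which they have rank $1$ over~$k(u)$. In Section~\ref{S:AS} we choose the
extension $k(t)/k(u)$ and bound the rank over $k(t)$ from below. In
Section~\ref{S:global} we embed $k(t)$ in $K$, bound the Selmer group over $K$,
and prove Theorem~\ref{T:main} and Corollary~\ref{C:fg}.

\subsubsection*{Notation}
Throughout, $k$ is a finite field of characteristic $2$, with algebraic closure
$\kbar$ and Frobenius automorphism $\gamma\in\Gal(\kbar/k)$, and $k_n$ is its
extension of degree~$n$. The symbol $\Tr$ without a subscript is the trace from a
finite field to~$\GF_2$. We put $\wp(z)=z^2+z$, and for elements of a field $L$
of characteristic $2$ we write $c\sim c'$ when $c+c'\in\wp(L)$. A place and its
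normalized valuation are denoted by the same letter. We write $\Sha$ for
Tate--Shafarevich groups, and Selmer groups are defined by flat cohomology.

\section{Basic facts about descent in characteristic two}
\label{S:basic}

Let $L$ be a local field of characteristic $2$, with valuation $w$ and finite
residue field. We call a class in $L/\wp(L)$ \emph{unramified} if it contains an
integral element. An integral $c$ with residue $\bar c$ satisfies $c\sim0$ if and
only if $\Tr\bar c=0$, so there are two unramified classes. If $c\sim0$ and
$w(c)<0$, then $w(c)$ is even.

The Artin--Schreier symbol $[c,x)=\Tr\Res(c\,dx/x)$ is a nondegenerate bilinear
pairing $L/\wp(L)\times L^*/L^{*2}\to\GF_2$, with the following standard
properties (see~\cite[Ch.~XIV]{Serre}).
\begin{itemize}
\item[(S1)] We have $[c,x)=0$ if and only if $x=z_1^2+z_1z_2+cz_2^2$ for some
$z_1,z_2\in L$. In particular, $[c,x)=0$ if $x\sim c$.
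\item[(S2)] If $c$ is integral, then $[c,x)=w(x)\Tr\bar c$.
\item[(S3)] If $L'/L$ is finite and separable, $c\in L$, and $x\in L'^{*}$, then
the symbol $[c,x)$ of $L'$ equals the symbol $[c,N_{L'/L}x)$ of~$L$.
\item[(S4)] If $c$ and $x$ lie in a global field, then the sum of their symbols
$[c,x)_w$ over all places $w$ is~$0$.
\end{itemize}

Now let $L$ be any field of characteristic $2$, and let $a,b\in L$ with $b$ not a
square. Put $E=E_{a,b}$ and $E'=E_{a,b^2}$. The curve $E$ has $j$-invariant
$1/b$, and its twist by the extension $\wp(z)=c$ is $E_{a+c,b}$. No point of
$E(L)$ has $x=0$, so $E(L)[2]=0$. An element $x\in L^*$ is the $x$-coordinate of
a point of $E(L)$ if and only if
\begin{equation}
\label{EQ:E}
x+a+b/x^2\sim0,
\end{equation}
and twice that point has $x$-coordinate $x^2+b/x^2$. It is the $x$-coordinate of
a point of $E'(L)$ if and only if
\begin{equation}
\label{EQ:Eprime}
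x+a+b/x\sim0.
\end{equation}

The isogeny $\varphi\colon E\to E'$ given by $(x,y)\mapsto(x^2,y^2+ax^2)$ has
kernel $\mu_2$, and the kernel of its dual $\phihat$ is generated by $(0,b)$. The
corresponding connecting homomorphisms are the injections
\begin{align*}
\alpha&\colon E(L)/\phihat E'(L)\to L/\wp(L), & (x,y)&\mapsto x+a\sim b/x^2,\\
\beta&\colon E'(L)/\varphi E(L)\to L^*/L^{*2}, & (x,y)&\mapsto x\quad(x\ne0),
\qquad (0,b)\mapsto b;
\end{align*}
see~\cite{Kramer}. Suppose $L$ is a global field. Then $db\ne0$, so $b$ is not a
square in any completion of~$L$. Let $\Sel^{\phihat}\subset L/\wp(L)$ and
$\Sel^\varphi\subset L^*/L^{*2}$ be the groups of classes that are everywhere
locally in the images of $\alpha$ and of~$\beta$. Their quotients by the global
images are $\Sha(E')[\phihat]$ and $\Sha(E)[\varphi]$, and the $2$-Selmer group
of $E$ lies in an exact sequence
\begin{equation}
\label{EQ:Selmer}
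0\to\langle b\rangle\to\Sel^\varphi\to\Sel^2(E/L)\to\Sel^{\phihat}.
\end{equation}

We will need to know the local images in three cases.

\begin{lemma}
\label{L:local}
Let $L$ be a local field as above, and let $\calA$ and $\calB$ be the images of
$\alpha$ and~$\beta$.
\begin{itemize}
\item[(a)] If $w(a)\ge0$ and $w(b)=0$, then $\calA$ is the group of unramified
classes, and the elements of $\calB$ have even valuation.
\item[(b)] If $w(b)>0$, then $\calA\subseteq\{0,a\}$, with equality if $[a,b)=0$.
\item[(c)] Suppose $w(a)=w(b)=-m$, with $m$ odd and positive, and put $c=a+b/a$.
If $[c,b)=1$, then $\calA=0$ and $E(L)$ is torsion-free. If $[c,b)=0$, then
$\calA\subseteq\{0,c\}$, and $[c,x)=0$ for all $x\in\calB$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a), one of $x+a$ and $b/x^2$ is integral, so the elements of $\calA$ are
unramified. Both curves have good ordinary reduction. The reductions have equally
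many rational points, and $\phihat$ kills exactly two of them, so $\phihat$ is
not surjective on the points over the residue field. These points lift to $L$, so
$\calA\ne0$. If $x$ satisfies~\eqref{EQ:Eprime} and $w(x)\ne0$, then the left
side of~\eqref{EQ:Eprime} has valuation $-|w(x)|$, so $w(x)$ is even.

In case (b), a point with $w(x)>0$ has $x+a\sim a$, and a point with $w(x)\le0$
has $b/x^2\sim0$. Suppose that $[a,b)=0$ and $a\not\sim0$. By (S1) we can write
$b=z^2+zx+ax^2$, where $x\ne0$ because $b$ is not a square. Then
$b/x^2\sim a\not\sim0$, which forces $w(x)>0$. Hence $x$ satisfies~\eqref{EQ:E},
and gives a point with image~$a$.

We turn to case (c). Let $(x,y)\in E(L)$. We cannot have $w(x)>0$, since the left
side of~\eqref{EQ:E} would have the odd negative valuation $-m-2w(x)$. If
$w(x)=0$, the leading terms of $a$ and $b/x^2$ must cancel. Then $x^2$ and $b/a$
have the same residue, so $x\sim b/a$, and the image of the point is~$c$. In this
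case $c\sim b/x^2$, so $[c,b)=0$ by~(S1). If $w(x)<0$, then $w(b/x^2)>-m$, and we
must have $w(x)\le-m$ to keep the left side of~\eqref{EQ:E} from having
valuation~$-m$. Thus $w(b/x^2)>0$, the image of the point is $0$, and doubling the
point doubles $w(x)$, so that the point has infinite order. This proves the
statements about $\calA$ and about torsion.

Finally, suppose that $[c,b)=0$ and that $x$ satisfies~\eqref{EQ:Eprime}. To show
that $[c,x)=0$ we may replace $x$ with $b/x$, and so assume $w(x)\le w(b/x)$.
Then~\eqref{EQ:Eprime} forces $w(x)\le-m$. If $w(x)<-m$, then $w(x)$ is even and
$b/x\sim0$. So $[b/a,x)=0$ by (S2), and $[a,x)=0$ because $x\sim a$. If
$w(x)=-m$, then the leading terms of $x$ and $a$ cancel, so $b/x\sim b/a$ and
$x\sim c$. In both cases $[c,x)=0$.
\end{proof}

\section{A family of elliptic curves of rank one}
\label{S:rankone}

We say that a quadruple $(P,m,f,h)$ is \emph{admissible} over $k$ if
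\begin{itemize}
\item $P\in k[u]$ is monic and irreducible, of odd degree;
\item $m$ is an odd positive integer;
\item $f\in k[u]$ is prime to $P$, with $\deg f<m\deg P$ and
$\Tr(1/f \bmod P)=1$;
\item $h\in k[u]$ satisfies $\Tr(h\bmod P)=0$.
\end{itemize}
The quadruple remains admissible over $k_e$ if $e$ is odd and prime to $\deg P$.
The \emph{associated curve} is $E=E_{a,b}$, where
$$a=\frac{f}{P^m}+h \text{\qquad and\qquad} b=\frac1{P^m}.$$
Part (c) of Lemma~\ref{L:local} applies at $P$, part (b) applies at $\infty$, and
part (a) applies everywhere else. Note that $h\sim0$ at $P$ and that $a\sim h$
at~$\infty$.

\begin{lemma}
\label{L:atP}
We have $[a,b)_P=[a,b)_\infty=0$. Let $L$ be a finite unramified extension of the
completion $k(u)_P$, and let $\calA$ and $\calB$ be the images of $\alpha$ and
$\beta$ over~$L$.
\begin{itemize}
\item[(a)] If the extension has odd degree, then $\calA=0$ and $E(L)$ is
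torsion-free.
\item[(b)] If it has even degree, then $\calA\subseteq\{0,a\}$, and $[a,x)=0$ for
all $x\in\calB$.
\end{itemize}
\end{lemma}

\begin{proof}
By (S2), the symbol $[f/P^m,b)$ vanishes at every place other than $P$, so it
vanishes at $P$ by~(S4). Since $h\sim0$ at $P$ we get $[a,b)_P=0$, and then (S2)
and (S4) give $[a,b)_\infty=0$. The unit $b/a$ reduces to $1/f$ at $P$, so the
element $c=a+b/a$ satisfies $[c,b)_P=1$. By (S3), the symbol $[c,b)$ of $L$ is
the degree of the extension modulo~$2$. If this degree is even, then $b/a\sim0$
in $L$, and so $c\sim a$. Now apply Lemma~\ref{L:local}(c).
\end{proof}

We will often use the fact that a class in $k(u)/\wp(k(u))$ that is unramified at
all finite places is represented by a constant or by a polynomial of odd degree,
and by a constant if it is unramified at $\infty$ as well.

\begin{lemma}
\label{L:analytic}
The curve associated with an admissible quadruple satisfies
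$$\ord_{s=1}L(E/k(u),s)\le2.$$
\end{lemma}

\begin{proof}
If $\gamma$ acts on a finite-dimensional vector space $W$, let $\mu(W)$ be the
multiplicity of $1$ as a root of its characteristic polynomial. Let
$\Sel^\varphi_\infty$, $\Sel^{\phihat}_\infty$, $\Sel^2_\infty$, and
$\Sha_\infty$ be the direct limits of the Selmer groups and of the
Tate--Shafarevich groups of $E$ over the fields $k_n(u)$.

Let $R$ be the permutation representation of $\gamma$ over $\GF_2$ on the roots
of~$P$. Since $\deg P$ is odd, $\mu(R)=1$. By Lemma~\ref{L:local}(a), the group
$\Sel^\varphi_\infty$ lies in the span of the linear factors of $P$, which is a
copy of~$R$. Next, at each root of $P$ and at $\infty$ the local image of
$\alpha$ has order at most~$2$. Recording at which of these places a class is
ramified therefore gives an equivariant homomorphism
$\Sel^{\phihat}_\infty\to R\oplus\GF_2$. A class in the kernel is everywhere
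unramified, hence constant, hence zero in the limit. So~\eqref{EQ:Selmer} shows
that $\Sel^2_\infty$ is finite and that
\begin{equation}
\label{EQ:mu}
\mu(\Sel^2_\infty)\le(\mu(R)-1)+(\mu(R)+1)=2 .
\end{equation}

Let $X$ be the minimal elliptic surface over $k$ with generic fiber $E$, let
$\Xbar$ be its base extension to $\kbar$, and let $N\subset\NS(\Xbar)$ be
generated by the zero section and the components of the fibers. We recall three
standard facts. First, the order of the pole of $\zeta(X,s)$ at $s=1$ is
$\ord_{s=1}L(E,s)+\mu(N\otimes\Q)$, and $\NS(\Xbar)/N$ is the finitely generated
group $\Lambda=E(\kbar(u))$; see~\cite{Tate} and~\cite[Lecture~3]{Ulmer:PCMI}.
Second, the order of this pole equals $\mu(H^2(\Xbar,\Q_2(1)))$. Indeed,
crystalline cohomology gives the usual factors of the zeta function~\cite{KM},
and the flat cohomology group $H^2(\Xbar,\Q_2(1))$ is the subspace of
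$H^2_{\mathrm{crys}}(\Xbar)\otimes\Q$ on which the absolute Frobenius acts
as~$2$~\cite[\S II.5]{Illusie}. Third, there is an exact sequence
$$0\to\NS(\Xbar)\otimes\Q_2\to H^2(\Xbar,\Q_2(1))\to T\otimes\Q\to0,$$
where $T$ is the $2$-adic Tate module of $\Br(\Xbar)$~\cite[\S II.5]{Illusie},
and $\Br(\Xbar)\cong\Sha_\infty$~\cite[\S4]{Grothendieck}. Together these give
$$\ord_{s=1}L(E,s)=\mu(\Lambda\otimes\Q)+\mu(T\otimes\Q).$$

The group $\Sel^2_\infty$ is an extension of $\Sha_\infty[2]$ by
$\Lambda/2\Lambda$, and $T/2T$ embeds in $\Sha_\infty[2]$. Reducing a
characteristic polynomial modulo $2$ cannot decrease the multiplicity of the
root~$1$. Therefore
$$\ord_{s=1}L(E,s)\le\mu(\Lambda/2\Lambda)+\mu(T/2T)\le\mu(\Sel^2_\infty),$$
and the lemma follows from~\eqref{EQ:mu}.
\end{proof}

The next proof uses three theorems about an elliptic curve $E$ over a global
function field, each of which is valid in characteristic~$2$.
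\begin{itemize}
\item[(CT)] The quotient of $\Sha(E)[2^\infty]$ by its maximal divisible subgroup
has a nondegenerate alternating pairing (Cassels and Tate;
see~\cite{GA,PS}).
\item[(TY)] The corank of the $2^\infty$-Selmer group of $E$ has the same parity
as $\ord_{s=1}L(E,s)$ (Trihan and Yasuda~\cite{TY}).
\item[(Q)] If $E$ is non-isotrivial and $\ord_{s=1}L(E,s)=1$, then $E$ has
rank~$1$ (Qiu~\cite{Qiu}).
\end{itemize}

\begin{theorem}
\label{T:rankone}
If $(P,m,f,h)$ is admissible over $k$ and $h$ is a nonzero polynomial of odd
degree, then the associated curve has rank $1$ over~$k(u)$.
\end{theorem}

\begin{proof}
An element of $\Sel^\varphi$ has even valuation at all finite places other than
$P$, and constants are squares, so $\Sel^\varphi=\langle b\rangle$ and
$\Sha(E)[\varphi]=0$.

We claim that $\Sel^{\phihat}=\{0,h\}$. The class of $h$ is nonzero because
$\deg h$ is odd. It is trivial at $P$ and unramified at the other finite places,
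and at $\infty$ it equals $a$, with $[a,b)_\infty=0$. So it lies in
$\Sel^{\phihat}$, by Lemma~\ref{L:local}. Conversely, Lemmas~\ref{L:local}
and~\ref{L:atP} show that any element of $\Sel^{\phihat}$, after the addition of
$h$ if necessary, is unramified everywhere and trivial at~$\infty$. Such a class
is zero, and the claim follows.

By~\eqref{EQ:Selmer}, the rank is at most~$1$. Suppose it is~$0$. Then $E(k(u))$
has odd order, so the global image of $\alpha$ is trivial and $\Sha(E')[\phihat]$
has order~$2$. The exact sequence
$$0\to\Sha(E')[\phihat]\to\Sha(E')[2]\to\Sha(E)[\varphi]$$
shows that $\Sha(E')[2]$ has order~$2$. A nontrivial cyclic group has no
nondegenerate alternating pairing, so (CT) gives
$\Sha(E')[2^\infty]\cong\Q_2/\Z_2$. By (TY), the function $L(E',s)=L(E,s)$
vanishes to odd order at $s=1$, and by Lemma~\ref{L:analytic} the order is~$1$.
Now (Q) says that $E$ has rank $1$, a contradiction.
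\end{proof}

\begin{remark}
The simplest example is $(P,m,f,h)=(u,1,1,u)$ over $\GF_2$. The curve is
$y^2+xy=x^3+(u+1/u)x^2+1/u$, and $(1/u,0)$ is a point of infinite order.
\end{remark}

\section{Rational points over Artin--Schreier extensions}
\label{S:AS}

Our next task is to find a rational function field over which a prescribed number
of twists from Theorem~\ref{T:rankone} contribute to the rank.

\begin{lemma}
\label{L:V}
Let $s$ be $0$ or an odd positive integer. There are an odd integer $e$ and a
$\gamma$-stable additive subgroup $V\subseteq k_e$ such that $V\setminus\{0\}$
consists of $s$ orbits of $\gamma$, all of length~$e$. The same is then true of
the set of nontrivial characters of~$V$.
\end{lemma}

\begin{proof}
For $s=0$ take $V=0$ and $e=1$. Otherwise choose $\nu$ with $s\mid2^\nu-1$, so
large that $e=(2^\nu-1)/s$ exceeds $2^{\nu/2}$. An element $\zeta$ of order $e$
in $\GF_{2^\nu}^*$ lies in no proper subfield, so multiplication by $\zeta$ makes
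$\GF_{2^\nu}$ a simple $\GF_2[\Z/e\Z]$-module, with $s$ nonzero orbits of
length~$e$. By the normal basis theorem, $k_e$ is a nonzero free module over this
semisimple ring, with the generator acting as~$\gamma$. So $k_e$ contains a copy
$V$ of our simple module. The last statement holds because $\gamma^i-1$ is
invertible on $V$, and hence on its dual, whenever $e\nmid i$.
\end{proof}

Fix $s$, $e$, and $V$ as in the lemma. Let $A=\prod_{v\in V}(T-v)$, which is a
separable additive polynomial in $k[T]$, and view $k(u)$ as a subfield of $k(t)$
by setting $u=A(t)$. The conjugates of $t$ over $k(u)$ are the $t+v$ with
$v\in V$. The extension $k_e(t)/k(u)$ is unramified at the finite places, and it
is Galois with group $V\rtimes\Gal(k_e/k)$.

An element of this group that acts as $\gamma$ on $k_e$ permutes the $t+v$ by an
affine map $v\mapsto\gamma v+v_0$. This map has a fixed point, because $\gamma-1$
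is invertible on~$V$. Consequently:
\begin{itemize}
\item[($*$)] such an element has order $e$, and it permutes the conjugates of $t$
with one fixed point and $s$ further cycles, each of length~$e$.
\end{itemize}

\begin{theorem}
\label{T:lower}
Let $(P,m,f,h)$ be admissible over $k$, with $\deg P\equiv1\bmod 2e$, and let $E$
be the associated curve. The rank of $E(k(t))$ is at least $s$ if $h=0$, and at
least $s+1$ if $\deg h=3$.
\end{theorem}

\begin{proof}
Decompose $W=E(k_e(t))\otimes\Q$ into eigenspaces $W_\chi$ for the characters
$\chi$ of~$V$. A nontrivial $\chi$ cuts out a quadratic extension of $k_e(u)$
inside $k_e(t)$. This extension has genus $0$, has constant field $k_e$, and is
ramified only at $\infty$, so it is given by $\wp(z)=h_\chi$ for a polynomial
$h_\chi\in k_e[u]$ of degree~$1$. Thus
$$W_\chi\cong E_{a+h_\chi,b}(k_e(u))\otimes\Q .$$

The polynomial $P$ remains irreducible over $k_e$, and ($*$) applies to its
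Frobenius element. So $P$ splits completely in $k_e(t)/k_e(u)$, and
$\Tr(h_\chi\bmod P)=0$. It follows that $(P,m,f,h+h_\chi)$ is admissible
over~$k_e$. As $h+h_\chi$ has degree $1$ or $3$, Theorem~\ref{T:rankone} gives
$\dim W_\chi=1$.

The space $E(k(t))\otimes\Q$ consists of the elements of $W$ fixed by the cyclic
group $\Gal(k_e(t)/k(t))$. This group permutes the lines $W_\chi$ with
$\chi\ne1$ freely, in $s$ orbits, and each orbit contributes one dimension of
invariants. The trivial character contributes $E(k(u))\otimes\Q$, which has
dimension $1$ when $\deg h=3$, again by Theorem~\ref{T:rankone}.
\end{proof}

\section{Mordell--Weil groups over global fields of characteristic two}
\label{S:global}

Let $K$ be a global field of characteristic $2$, with constant field $k$ and
genus~$g$. We first prove the results of the introduction, postponing three
lemmas in Galois theory that supply a suitable function $t\in K$ and suitable
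primes~$P$.

\begin{proof}[Proof of Theorem~{\rm\ref{T:main}}]
Put $s=r$ if $r$ is odd or $0$, and $s=r-1$ otherwise. Choose $e$, $V$, and $A$
as in Section~\ref{S:AS}. Let $t\in K$ be the function given by Lemma~\ref{L:t}
below, whose only pole is a place $w_\infty$, and put $u=A(t)$. By
Lemma~\ref{L:P} below, there are infinitely many monic irreducible $P\in k[u]$,
unramified in $K$, with the following properties.
\begin{itemize}
\item[(P1)] We have $\deg P\equiv1\bmod 2e$.
\item[(P2)] Exactly $s+1$ of the places of $K$ above $P$ have odd degree
over~$P$. We denote the others by $w_1,\dots,w_\lambda$, and we let $N_i$ be the
norm from $K_{w_i}$ to $k(u)_P$.
\item[(P3)] Let $S$ consist of $w_\infty$ and the places above~$P$. A class in
$K/\wp(K)$ that is unramified everywhere and trivial at each place of $S$ is
zero.
\item[(P4)] If $z_1,\dots,z_\lambda\in K^*$ and $\prod_iN_i(z_i)$ is a square in
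$k(u)_P$, then $z_i\,N_{K/k(t)}(z_i)$ is a square in $K$ for every~$i$.
\end{itemize}
Fix such a~$P$.

\emph{Step {\rm1:} The choice of the curve}.
Let $U\subset K^*/K^{*2}$ be the group of classes with even valuation
outside~$S$. By (P3) and class field theory, the ring of $S$-integers has odd
class number. So $U$ is the group of $S$-units modulo squares, and since $\#k^*$
is odd we have
$$\dim U=\#S-1=s+1+\lambda .$$
By (P1) and ($*$), the polynomial $P(A(t))$ has $s+1$ irreducible factors in
$k[t]$. They span a subspace $U_0\subseteq U$, whose dimension is $s+1$ because
$P$ is unramified in~$K$. The norm $N_{K/k(t)}$ takes $U$ into~$U_0$. Let
$x_1,\dots,x_\lambda\in K^*$ represent a basis for a complement of $U_0$ in~$U$.

The $\lambda^2$ elements $y_{ij}=N_i(x_j)$ are independent modulo squares in
$k(u)_P$. Indeed, if $\prod_{i,j} y_{ij}^{\eps_{ij}}$ is a square, then (P4) shows
that each $\prod_jx_j^{\eps_{ij}}$ lies in $U_0$, so all of the $\eps_{ij}$ are
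even. Since the symbol is nondegenerate, the additive map
$$\Phi\colon k(u)_P\to\GF_2^{\lambda\times\lambda},\qquad
c\mapsto\bigl([c,y_{ij})_P\bigr)_{i,j}$$
is surjective. Each $y_{ij}$ is a norm from an unramified extension of even
degree, so it has even valuation, and $\Phi$ vanishes on integral elements
by~(S2). Hence there is an $m_0$ such that $\Phi$ is surjective on the set of
fractions $f_1/P^{m_0}$ with $\deg f_1<m_0\deg P$.

Choose an odd $m>m_0$, and a nonzero $f_0\in k[u]$ with $\deg f_0<\deg P$ and
$\Tr(1/f_0\bmod P)=1$. Then choose $f_1$ so that $f=f_0+P^{m-m_0}f_1$ makes
$\Phi(f/P^m)$ the identity matrix. If $r=s$, let $h=0$. If $r=s+1$, let
$h=u^3+\kappa$, with $\kappa\in k$ chosen so that $\Tr(h\bmod P)=0$; this can be
done because $\deg P$ is odd. The quadruple $(P,m,f,h)$ is admissible, and we let
$E=E_{a,b}$ be the associated curve. Since $h\sim0$ at $P$, property (S3) gives
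\begin{equation}
\label{EQ:delta}
[a,x_j)_{w_i}=\delta_{ij}\qquad(1\le i,j\le\lambda).
\end{equation}

\emph{Step {\rm2:} The Selmer groups over $K$}.
Lemma~\ref{L:local}(a) applies at every place outside $S$, so
$\Sel^\varphi\subseteq U$. By Lemma~\ref{L:atP}(b), the $\lambda$ linear forms
$x\mapsto[a,x)_{w_i}$ vanish on $\Sel^\varphi$, and by~\eqref{EQ:delta} they are
independent on~$U$. Therefore
$$\dim\Sel^\varphi\le s+1 .$$

We claim that $\Sel^{\phihat}\subseteq\{0,h\}$. By Lemma~\ref{L:local}(b), an
element of $\Sel^{\phihat}$ is equal to $0$ or $h$ at~$w_\infty$. Add $h$ to it,
if necessary, to get a class $c$ that is trivial at~$w_\infty$. The class of $h$
is unramified outside $S$ and trivial above~$P$. So $c$ is unramified outside
$S$, and by Lemma~\ref{L:atP} it is trivial at the places of odd degree over $P$
and equal to $\eps_ia$ at $w_i$, for some $\eps_i\in\GF_2$. Because $x_j$ has even
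valuation outside $S$, we find from (S2), (S4), and~\eqref{EQ:delta} that
$$0=\sum_w[c,x_j)_w=\sum_i\eps_i[a,x_j)_{w_i}=\eps_j$$
for every~$j$. Thus $c$ is trivial at each place of $S$, and $c=0$ by~(P3). This
proves the claim.

It now follows from~\eqref{EQ:Selmer} that the dimension of $\Sel^2(E/K)$ is at
most $s$ when $h=0$ and at most $s+1$ otherwise. In both cases it is at most~$r$.

\emph{Step {\rm3:} Conclusion}.
By Theorem~\ref{T:lower}, the subgroup $E(k(t))$ of $E(K)$ has rank at least~$r$.
Comparing this with Step~2, we see that $E(K)$ has rank exactly $r$ and that
$\Sha(E/K)[2]=0$. There is at least one place of odd degree over $P$, so $E(K)$
is torsion-free by Lemma~\ref{L:atP}(a). This gives statement~(2). Kato and
Trihan~\cite{KT} proved that if one primary component of the Tate--Shafarevich
group of an abelian variety over a global function field is finite, then the
whole group is finite and the conjecture of Birch and Swinnerton-Dyer holds; the
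prime is allowed to be the characteristic. This gives statement~(3).

Statement (1) holds because $j(E)=P(u)^m$. The only supersingular $j$-invariant
in characteristic $2$ is $0$, so the places where $E$ has potentially good
supersingular reduction are exactly those above~$P$. This set of places is an
invariant of the geometric isogeny class. Thus different choices of $P$ give
curves that are not geometrically isogenous.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{C:fg}}]
Choose a transcendental $z\in K$, and let $K_0$ be the algebraic closure of
$\GF_2(z)$ in~$K$. It is a global field. Its extension $K_0^{1/2}$ is quadratic
and not contained in $K$, so $K/K_0$ is separable, and $K$ is the function field
of a geometrically integral variety $Y$ over~$K_0$. If $E$ is an elliptic curve
over $K_0$ with $E(K)\ne E(K_0)$, then there is a nonconstant rational map from
$Y$ to $E$, so $E$ is geometrically an isogeny factor of the Albanese variety
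of~$Y$. This can happen for only finitely many of the curves that
Theorem~\ref{T:main} provides over~$K_0$.
\end{proof}

It remains to construct $t$ and~$P$. We keep $s$, $e$, $V$, and $A$ fixed. Given
$t\in K$ with $K/k(t)$ finite and separable, put $u=A(t)$ and let $\Omega$ be a
separable closure of~$K$. Let $\Sigma$ be the set of $k(u)$-embeddings of $K$
into~$\Omega$. It is the disjoint union of the \emph{blocks}
$$\Sigma_v=\{\sigma\in\Sigma:\sigma(t)=t+v\}\qquad(v\in V),$$
each of size $[K:k(t)]$. Let $M$ be the compositum of $\kbar$ and all of the
fields $\sigma(K)$. The group $G=\Gal(M/\kbar(t))$ acts faithfully on $\Sigma$
and preserves each block.

\begin{lemma}
\label{L:t}
There are a prime $n>\max(e,2g+6)$ and a function $t\in K$ such that the polar
divisor of $t$ is a place $w_\infty$ of degree $n$, the extension $K/k(t)$ is
separable, and $G$ contains $\Gamma=\prod_{v\in V}\Alt(\Sigma_v)$.
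\end{lemma}

\begin{proof}
By the Riemann hypothesis for the $L$-functions of unramified characters, every
divisor class of $K$ of sufficiently large degree contains a place. Fix a place
$z_1$ of prime degree~$\ell$. For a large prime $n$, choose a place $z_2$ of
degree $n-\ell>\ell+2$, a place $w_\infty$ linearly equivalent to $z_1+z_2$, and a
function $t$ with divisor $z_1+z_2-w_\infty$. Then $K/k(t)$ has odd degree $n$, so
it is separable.

The Galois group of the normal closure of $K/k(t)$ is primitive, because $n$ is
prime. A Frobenius element at $t=0$ has two cycles, of coprime lengths $\ell$ and
$n-\ell$, so one of its powers is an $\ell$-cycle. By Jordan's
theorem~\cite[Thm.~13.9]{Wielandt} the group contains the alternating group, and
hence so does the geometric Galois group, which is normal with cyclic quotient.
Therefore the commutator subgroup $G'$ of $G$ is a subgroup of $\Gamma$ that maps
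onto each factor.

Suppose $G'\ne\Gamma$. The factors of $\Gamma$ are nonabelian simple groups, so
there are $v\ne v'$ for which the image of $G'$ in
$\Alt(\Sigma_v)\times\Alt(\Sigma_{v'})$ is the graph of an isomorphism. As $n>6$,
this isomorphism comes from a unique bijection $\Sigma_v\to\Sigma_{v'}$, and as
$G$ normalizes $G'$, the bijection is $G$-equivariant. By Galois theory there is
then a $\kbar$-automorphism $\iota$ of $K\kbar$ with $\iota(t)=t+v+v'$.

The extension $K\kbar/\kbar(t)$ has no nontrivial automorphisms, so $\iota$ is
unique. It follows that $\iota^2=1$ and, since $v+v'\in k_e$, that $\iota$
commutes with~$\gamma^e$. The involution $\iota$ permutes the $n$ geometric poles
of $t$, and it fixes one of them because $n$ is odd. But $\gamma^e$ permutes
these poles transitively, so $\iota$ fixes all of them. This is impossible,
because a nontrivial automorphism of a curve of genus $g$ has at most $2g+2$
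fixed points.
\end{proof}

From now on $t$ is as in Lemma~\ref{L:t}. Let $D\subset K/\wp(K)$ be the group of
classes that are unramified everywhere and trivial at~$w_\infty$. Since
$w_\infty$ has odd degree, $D$ contains no nonzero constant class, so it injects
into $K\kbar/\wp(K\kbar)$. In particular its dimension $\rho$ is at most~$g$.

\begin{lemma}
\label{L:indep}
Let $(c_\sigma)_{\sigma\in\Sigma}$ be elements of $K$, and suppose that every
block contains at least two $\sigma$ with $c_\sigma=0$.
\begin{itemize}
\item[(a)] If $\sum_\sigma\sigma(c_\sigma)=0$, then
$c_\sigma=\Tr_{K/k(t)}c_\sigma$ for all~$\sigma$.
\item[(b)] If $\sum_\sigma\sigma(c_\sigma)\in\wp(M)$ and the class of each
$c_\sigma$ lies in $D$, then $c_\sigma\in\wp(K)$ for all~$\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\approx$ for equality in case (a), and for congruence modulo $\wp(M)$ in
case~(b). Let $\sigma\in\Sigma_v$ be such that $c=c_\sigma$ is nonzero, and let
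$\sigma_1,\sigma_2\in\Sigma_v$ be distinct embeddings with
$c_{\sigma_1}=c_{\sigma_2}=0$. Apply the $3$-cycle
$(\sigma\ \sigma_1\ \sigma_2)\in\Gamma$ to the given relation, and add the result
to the relation itself. We get $\sigma(c)\approx\sigma_1(c)$. Since $\Gamma$ is
doubly transitive on $\Sigma_v$, we have $\sigma(c)\approx\sigma'(c)$ for all
$\sigma'\in\Sigma_v$. Summing over $\sigma'$, and recalling that $n$ is odd, we
find that
$$\sigma(c)\approx\sigma(\Tr_{K/k(t)}c).$$
This proves~(a).

In case (b), the class of $\Tr_{K/k(t)}c$ is everywhere unramified, because local
traces commute with $\wp$ and preserve integrality. So this trace lies in
$\wp(\kbar(t))$, and $\sigma(c)\in\wp(M)$. Thus $\sigma(c)$ corresponds to a
homomorphism from the stabilizer $G_\sigma=\Gal(M/\sigma(K)\kbar)$ to~$\GF_2$.
The group $G_\sigma\cap\Gamma$ is perfect and $G_\sigma\Gamma=G$, so this
homomorphism extends to~$G$. In other words, $c\sim c_0$ in $K\kbar$ for some
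$c_0\in\kbar(t)$. Taking traces gives $c_0\sim\Tr_{K/k(t)}c\sim0$ in $\kbar(t)$.
Hence $c\in\wp(K\kbar)$, and since the class of $c$ lies in $D$ we have
$c\in\wp(K)$.
\end{proof}

\begin{lemma}
\label{L:P}
There are infinitely many monic irreducible $P\in k[u]$, unramified in $K$, that
satisfy {\rm(P1)}--{\rm(P4)}.
\end{lemma}

\begin{proof}
We construct a suitable Frobenius element. Start with any
$\tau\in\Gal(\Omega/k(u))$ that acts as $\gamma$ on~$\kbar$. By ($*$), it permutes
the blocks in $s+1$ cycles of odd length, one of which is a fixed block. Choose
one block $\Sigma_v$ from each cycle, and let $d$ be the length of that cycle. If
we multiply $\tau$ on the right by a lift of an element
$\eta\in\Alt(\Sigma_v)\subseteq G$, then the permutation $\tau^d$ of $\Sigma_v$ is
multiplied by $\eta$, and the other cycles of blocks are unaffected. We can
therefore arrange that on each chosen block, $\tau^d$ is the disjoint product of
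$\rho$ or $\rho+1$ transpositions (according to its sign) and a single cycle
through the remaining elements. This last cycle has odd length at least $3$,
because $n>2\rho+6$. Now $\tau$ has exactly $s+1$ cycles of odd length on
$\Sigma$, and every block contains at least three elements of such cycles.

Let $(\sigma_i\ \sigma_i')$, for $1\le i\le\rho$, be distinct $2$-cycles of $\tau$
in the fixed block, and let $c_1,\dots,c_\rho\in K$ represent a basis of~$D$.
Choose $\theta_{ij}\in\Omega$ with $\wp(\theta_{ij})=\sigma_i(c_j)$. Then
$\wp(\tau\theta_{ij})=\sigma_i'(c_j)$, and $\tau^2\theta_{ij}+\theta_{ij}$ lies
in~$\GF_2$. By Lemma~\ref{L:indep}(b), the $2\rho^2$ elements $\sigma_i(c_j)$ and
$\sigma'_i(c_j)$ are independent in $M/\wp(M)$. So for any $\eps_{ij}\in\GF_2$
there is an $\eta\in\Gal(\Omega/M)$ that fixes each $\tau\theta_{ij}$ and sends
each $\theta_{ij}$ to $\theta_{ij}+\eps_{ij}$. We then have
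$(\tau\eta)^2\theta_{ij}=\tau^2\theta_{ij}+\eps_{ij}$. Replacing $\tau$ with a
suitable $\tau\eta$, which does not change its action on $\kbar$ or on $\Sigma$,
we may assume that
\begin{equation}
\label{EQ:theta}
\tau^2\theta_{ij}=\theta_{ij}+\delta_{ij}.
\end{equation}

Let $H\subset\Omega$ be a finite Galois extension of $k(u)$ that contains $K$,
$k_{2e}$, and the~$\theta_{ij}$. By the Chebotarev density
theorem~\cite[Ch.~9]{Rosen}, there are infinitely many finite primes $P$ of
$k(u)$, unramified in $H$, for which $\tau|_H$ is the Frobenius element of some
place of $H$ above~$P$. We check that every such $P$ has the required properties.

Property (P1) holds because $\tau$ acts as $\gamma$ on~$k_{2e}$. The places of $K$
above $P$ correspond to the cycles of $\tau$ on $\Sigma$, and their degrees over
$P$ are the lengths of the cycles; this gives~(P2). By~\eqref{EQ:theta}, a class
$\sum_j\eps_jc_j\in D$ is trivial at the place corresponding to
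$(\sigma_i\ \sigma'_i)$ only if $\eps_i=0$; this gives~(P3).

For (P4), complete $H$ at the chosen place. Then $N_i(z_i)$ is the product of the
$\sigma(z_i)$, where $\sigma$ runs through the cycle corresponding to~$w_i$. The
derivation $d/du$ extends to $H$ and to its completion, and it commutes with the
embeddings~$\sigma$. Put $c_\sigma=z_i^{-1}\,dz_i/du$ if $\sigma$ lies in the cycle
of $w_i$, and $c_\sigma=0$ if $\sigma$ lies in a cycle of odd length. If
$\prod_iN_i(z_i)$ is a square, then its logarithmic derivative
$\sum_\sigma\sigma(c_\sigma)$ is~$0$. Lemma~\ref{L:indep}(a) now shows that the
logarithmic derivative of $z_i$ equals its own trace to $k(t)$, which is the
logarithmic derivative of $N_{K/k(t)}(z_i)$. So $z_i\,N_{K/k(t)}(z_i)$ has
derivative $0$, and is therefore a square in~$K$.
\end{proof}

\end{document}
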